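\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\normalfont(\roman*)}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\re}{Re}
\newcommand{\CAR}{\Cdim_{AR}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
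\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Conformal dimension of obstructed Thurston and anti-Thurston maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An expanding Thurston or anti-Thurston map without periodic critical points determines a metric on the $2$-sphere, unique up to quasisymmetry. We compute the conformal dimension of this metric for every obstructed map: it is the largest exponent at which a weighted Thurston matrix has leading eigenvalue one. This proves a conjecture of Bonk, Geyer, and Pilgrim. The formula holds both for the Ahlfors regular conformal dimension and for Pansu's conformal dimension. Except for quotients of torus maps, the exponent can be read off from the canonical obstruction. The main step is to build, from the canonical decomposition, a geometric model in the isotopy class of an iterate whose tiles are nearly as small as the obstruction allows. As applications, we characterize the maps of conformal dimension two and compute the dimension in a family of examples.
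\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Thurston's theorem \cite{DH} decides whether a postcritically finite branched covering of the sphere is equivalent to a rational map. The answer depends on the leading eigenvalues of certain matrices attached to multicurves. An obstructed map can be cut along its \emph{canonical obstruction} into simpler maps, by work of Pilgrim \cite{Pi1,Pi2} and Selinger \cite{Se1,Se2}. Geyer and Hlushchanka \cite{GH} extended this theory to orientation-reversing maps. They used it to classify critically fixed anti-Thurston maps, for which the canonical obstruction consists of Levy curves.

This paper concerns the opposite situation of \emph{expanding} maps, which have no Levy cycles at all. Such a map has a geometry of its own even when it is obstructed, given by a \emph{visual metric} on $S^2$. In the absence of periodic critical points, this metric is quasisymmetrically equivalent to the round one exactly when the map is conjugate to a rational map \cite{BM,HP1}. The \emph{conformal dimension}, which is the infimum of the dimensions of all quasisymmetrically equivalent metrics, measures how badly this fails. It plays the same role here as it does for hyperbolic groups with $2$-sphere boundary \cite{BK}.

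Bonk, Geyer, and Pilgrim conjectured that the Ahlfors regular conformal dimension of an obstructed map is determined by its obstructions through an explicit formula; see \cite[Sec.~6]{Bo} and \cite{HP2}. The conjecture is a quantitative form of Thurston's theorem. Ha\"{\i}ssinsky and Pilgrim \cite{HP2} proved that the conjectured value is a lower bound. They also treated quotients of affine torus maps, and showed that only these and rational maps can attain their Ahlfors regular conformal dimension \cite{HP3}. For Julia sets of hyperbolic rational maps, Pilgrim and D.~Thurston \cite{PT} bounded the conformal dimension in terms of energies of graph maps.

We prove the conjecture, for maps of either orientation. We also show that the dimension does not drop when the requirement of Ahlfors regularity is removed.

\subsection{Conformal dimension of obstructed maps}
Let $f$ be an expanding (anti-)Thurston map without periodic critical points. We write $\Cdim(f)$ for the infimum of the Hausdorff dimensions of the metrics on $S^2$ that are quasisymmetrically equivalent to a visual metric. The same infimum over Ahlfors regular metrics is denoted by $\CAR(f)$. Periodic critical points have to be excluded for the latter to make sense, since in their presence visual metrics are not doubling.

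For a multicurve $\Gamma$ in the complement of the postcritical set and a real number $q\ge1$, let $A_q=A_q(f,\Gamma)$ be the matrix with entries
\begin{equation}\label{eq:matrix}
(A_q)_{\gamma,\gamma'}=\sum_{\delta}\deg(f\colon\delta\to\gamma')^{1-q},
\qquad \gamma,\gamma'\in\Gamma,
\end{equation}
where $\delta$ runs over the components of $f^{-1}(\gamma')$ homotopic to $\gamma$. Let $\lambda_q(f,\Gamma)$ be its spectral radius. For $q=2$ we get the usual Thurston matrix, and $f$ is \emph{obstructed} if $\lambda_2(f,\Gamma)\ge1$ for some $\Gamma$. Set
\[
Q(f,\Gamma):=\sup\big(\{1\}\cup\{q\ge1:\lambda_q(f,\Gamma)\ge1\}\big),
\qquad Q(f):=\sup_\Gamma Q(f,\Gamma).
\]

\begin{thmintro}\label{thm:a}
Let $f$ be an obstructed expanding Thurston or anti-Thurston map without periodic critical points. Then
\[
\Cdim(f)=\CAR(f)=Q(f).
\]
\end{thmintro}

The second equality is the conjecture of Bonk, Geyer, and Pilgrim. Although $Q(f)$ involves infinitely many multicurves, a single one is enough. As in \cite{GH}, a \emph{$(2,2,2,2)$-map} is a map whose orbifold has this signature.

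\begin{thmintro}\label{thm:b}
Let $f$ be an expanding Thurston or anti-Thurston map without periodic critical points that is not a $(2,2,2,2)$-map, and let $\Gamma_f$ be its canonical obstruction.
\begin{enumerate}
\item If $\Gamma_f=\emptyset$, then $\Cdim(f)=\CAR(f)=2$.
\item If $\Gamma_f\ne\emptyset$, then $\Cdim(f)=\CAR(f)=Q(f,\Gamma_f)$. This number is the largest real solution $q$ of
\[
\det\big(I-A_q(f,\Gamma_f)\big)=0.
\]
\end{enumerate}
\end{thmintro}

Part (i) is known and is included for completeness.

\subsection{Models for obstructed maps}
The new part of these theorems is mainly the upper bound. We first show that it can be certified by \emph{any} map $g$ isotopic to $f$, measured in \emph{any} metric: if the sum of the $q$-th powers of the diameters of the $n$-tiles of $g$ tends to zero, then $\CAR(f)\le q$ (Proposition~\ref{prop:criterion}). This rests on the description of conformal dimension by combinatorial modulus, due to Carrasco Piaggio \cite{CP} and, independently, to Keith and Kleiner. The idea of optimizing within a homotopy class comes from \cite{PT}. We then construct maps for which this bound is nearly sharp.

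\begin{thmintro}\label{thm:c}
Let $f$ be as in Theorem~\ref{thm:b}, with $\Gamma_f\neq\emptyset$, and let $q>Q(f,\Gamma_f)$. Then some iterate of $f$ is isotopic to a Thurston map $g$ with the following property. For a suitable Riemannian metric on $S^2$ with cone singularities, and a suitable Jordan curve through the postcritical set, the sums
\[
\sum_{X\text{ an $n$-tile of }g}(\diam X)^q
\]
tend to zero exponentially fast as $n\to\infty$.
\end{thmintro}

To get $g$, we join the small rational maps of the canonical decomposition by long flat cylinders. Gluings of this kind were used by Bartholdi and Dudko \cite{BD} to construct expanding metrics; our task is to get the sharp exponent. Since $\Gamma_f$ is a simple obstruction, the lengths can be chosen so that the preimages of the cylinders are together at least as long as the cylinders they have to fill. Compressing them lengthwise costs nothing, and then the cylinders contribute exactly the matrix $A_q$. The small rational maps contribute a rate less than one because $q>2$. Finally, a test function that decays slowly along the cylinders makes the transitions between these two regimes negligible.

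\subsection{Applications}
Apart from $(2,2,2,2)$-maps, our results show that the conformal dimension equals two exactly when no Thurston eigenvalue exceeds one. Together with \cite{HP3}, they determine all dimensions of Ahlfors regular metrics in the quasisymmetry class of an obstructed map of this kind. We also compute the dimension for obstructed maps given by pillows with flaps.

\subsection{Structure of the paper}
Sections~\ref{sec:prelim}--\ref{sec:thurston} collect background on conformal dimension, expanding maps, and canonical decompositions. The lower bound is proved in Section~\ref{sec:lower}, and the criterion for upper bounds in Section~\ref{sec:upper}. Section~\ref{sec:models} contains the proof of Theorem~\ref{thm:c}. We deduce Theorems~\ref{thm:a} and~\ref{thm:b} in Section~\ref{sec:proofs}, and give the applications in Section~\ref{sec:appl}.

\section{Notation and preliminaries}\label{sec:prelim}

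We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that is independent of the variable quantities, and $a\asymp b$ if $a\lesssim b\lesssim a$. The positive constants $c$ and $C$ may change from line to line. The indicator function of a set $E$ is $\one_E$.

Two metrics $\varrho$ and $\varrho'$ on a set are \emph{quasisymmetrically equivalent} if there is a homeomorphism $\omega$ of $[0,\infty)$ such that $\varrho(x,y)\le t\varrho(x,z)$ implies $\varrho'(x,y)\le\omega(t)\varrho'(x,z)$. In this case, for every $R$ there is $C$ such that
\begin{equation}\label{eq:qs}
\diam_\varrho(U\cup V)\le R\diam_\varrho U
\quad\Longrightarrow\quad
\diam_{\varrho'}V\le C\diam_{\varrho'}U
\end{equation}
for all non-empty bounded sets $U$ and $V$. A metric is \emph{Ahlfors $q$-regular} if every ball of radius $r$, with $r$ at most the diameter of the space, has $q$-dimensional Hausdorff measure $\asymp r^q$.

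We need one direction of the main result of \cite{CP}, which identifies the Ahlfors regular conformal dimension with the critical exponent of combinatorial modulus.

\begin{theorem}[Carrasco Piaggio]\label{thm:carrasco}
Let $(Z,\varrho)$ be a compact, connected, doubling metric space with more than one point, and let $q>1$. Suppose that for all $L\ge1$ and $\epsilon>0$ the following holds whenever $r/R$ is sufficiently small. For every $x\in Z$ and every $r$-separated set $\cN\subset Z$, there is $w\colon\cN\to[0,\infty)$ such that
\begin{enumerate}
\item $\sum_{z\in\cN}w(z)^q\le\epsilon$;
\item $\sum_i w(z_i)\ge1$ for every sequence $z_0,\dots,z_s$ of distinct points of $\cN$ with $z_0\in B(x,R)$, $z_s\notin B(x,2R)$, and $\varrho(z_i,z_{i+1})\le Lr$ for all $i<s$.
\end{enumerate}
Then the Ahlfors regular conformal dimension of $Z$ is at most $q$.
\end{theorem}

\section{Review of expanding Thurston maps}\label{sec:expanding}

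A \emph{Thurston map} is an orientation-preserving branched covering $f\colon S^2\to S^2$ of degree at least two whose postcritical set $P=P_f$ is finite. An \emph{anti-Thurston map} is the orientation-reversing counterpart. A map $g$ is \emph{isotopic} to $f$ if $g=f\circ\phi$ for a homeomorphism $\phi$ isotopic to the identity rel.\ $P$. A map is \emph{equivalent} to $f$ if it is conjugate to such a map $g$ by an orientation-preserving homeomorphism.

Fix a Jordan curve $\cC\supset P$. The \emph{$n$-tiles} are the closures of the components of $S^2\setminus f^{-n}(\cC)$. For $j\le n$, the map $f^j$ sends each $n$-tile homeomorphically onto an $(n-j)$-tile. A Thurston map is \emph{expanding} if the maximal diameter of the $n$-tiles tends to zero. It then has \emph{visual metrics}. These are all quasisymmetrically equivalent, and they are also visual for every iterate \cite[Ch.~8]{BM}. We call an anti-Thurston map $f$ expanding if $f^2$ is, and use the visual metrics of $f^2$. In particular, $\Cdim(f)$ and $\CAR(f)$ do not change under iteration.

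The next statement collects what we need from \cite[Chs.~5 and~8, Thm.~18.1]{BM}.

\begin{theorem}\label{thm:visual}
Let $f$ be an expanding Thurston map without periodic critical points, $\varrho$ a visual metric, and $\cC\supset P$ any Jordan curve. Then $(S^2,\varrho)$ is doubling, and there are $\Lambda>1$ and $\delta_0>0$ such that the following hold for all $n\geq 0$.
\begin{enumerate}
\item\label{it:tiles} Each $n$-tile has diameter $\lesssim\Lambda^{-n}$ and contains a ball of radius $\gtrsim\Lambda^{-n}$. Disjoint $n$-tiles are at distance $\gtrsim\Lambda^{-n}$.
\item\label{it:small} If $E$ is connected and $\diam f^n(E)\le\delta_0$, then $\diam E\lesssim\Lambda^{-n}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:visual}
In the setting of Theorem~\ref{thm:visual}, the following hold.
\begin{enumerate}
\item\label{it:count} For every $R$ there is $C$ such that a ball of radius $R\Lambda^{-n}$ meets at most $C$ tiles of level $n$, and contains at most $C$ preimages of any given point under $f^n$.
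\item\label{it:lifts} For an equicontinuous family of paths $[0,1]\to S^2$, all lifts by $f^n$ have diameter $\lesssim\Lambda^{-n}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part follows from doubling, Theorem~\ref{thm:visual}\ref{it:tiles}, and the injectivity of $f^n$ on $n$-tiles. For the second part, cut each path into a bounded number of pieces of diameter at most $\delta_0$.
\end{proof}

\section{Obstructions and decompositions}\label{sec:thurston}

\subsection{Background and setup}
Let $f$ be an (anti-)Thurston map. Homotopies of curves are taken in $S^2\setminus P$. A Jordan curve in $S^2\setminus P$ is \emph{essential} if each side contains at least two points of $P$. A \emph{multicurve} is a finite set of disjoint, pairwise non-homotopic essential curves. It is \emph{completely invariant} if the essential components of its preimage represent exactly the same homotopy classes as the multicurve itself. For a component $\delta$ of $f^{-1}(\gamma)$ we abbreviate $\deg\delta:=\deg(f\colon\delta\to\gamma)$.

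The function $q\mapsto\lambda_q(f,\Gamma)$ is continuous and non-increasing. Since degrees multiply under composition, we have the entrywise inequality
\begin{equation}\label{eq:iterate}
A_q(f^k,\Gamma)\ge A_q(f,\Gamma)^k,
\end{equation}
with equality if $\Gamma$ is completely invariant.

\subsection{Decomposition along a multicurve}\label{subsec:decomp}
Let $\Gamma\ne\emptyset$ be completely invariant. For a component $S$ of $S^2\setminus\bigcup\Gamma$, collapse each boundary curve of $S$ to a point, called a \emph{node}. This gives a \emph{small sphere} $\widehat S$, which we mark by its nodes and by $P\cap S$. It has at least three marked points. Let $Y$ be the disjoint union of the small spheres. Each $\gamma\in\Gamma$ gives two nodes of $Y$.

We call the components of $S^2\setminus f^{-1}(\bigcup\Gamma)$ \emph{pieces}. The same construction turns them into a disjoint union $Y'$ of spheres, and $f$ induces a branched covering $f\colon Y'\to Y$. A node of $Y'$ is called essential or inessential according to the type of its curve.

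Every inessential component of $f^{-1}(\bigcup\Gamma)$ bounds a unique disk that contains at most one point of $P$. We call the maximal disks of this kind \emph{caps}. There are three types of pieces.
\begin{itemize}
\item For each $S$ there is one \emph{principal} piece $S^\sharp$. The union of $S^\sharp$ and the adjacent caps is isotopic to $S$ rel.\ $P$.
\item Two consecutive preimage curves homotopic to the same $\gamma\in\Gamma$ bound an annulus disjoint from $P$. This annulus consists of one \emph{connecting} piece and the adjacent caps.
\item All other pieces lie inside caps.
\end{itemize}
The isotopy in the first item induces a homeomorphism $j\colon\widehat{S^\sharp}\to\widehat S$, well defined up to isotopy relative to the marked points of $\widehat S$. It sends essential nodes to the corresponding nodes and fixes the points of $P\cap S^\sharp$. If a cap adjacent to $S^\sharp$ contains $p\in P$, then $j$ sends the corresponding node to $p$. We set
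\[
F:=f\circ j^{-1}\colon Y\to Y.
\]
This map sends nodes to nodes and marked points to marked points, and all its critical values are marked. Its first return maps to periodic small spheres are the \emph{small maps}.

\subsection{Canonical decomposition}
The \emph{canonical obstruction} $\Gamma_f$ consists of the curves whose hyperbolic length tends to zero under iteration of Thurston's pullback map. For Thurston maps, the following results are due to Thurston, Pilgrim, and Selinger \cite{DH,Pi1,Se1,Se2}. See \cite[Secs.~4.3--4.5]{GH} for the statements in both orientations.

\begin{theorem}\label{thm:canonical}
Let $f$ be an (anti-)Thurston map that is not a $(2,2,2,2)$-map. Then all iterates of $f$ have the same canonical obstruction. It is empty if and only if $f$ is unobstructed, and in that case $f$ is equivalent to an (anti-)rational map. If $\Gamma_f\ne\emptyset$, then:
\begin{enumerate}
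\item\label{it:simple} $\Gamma_f$ is completely invariant and simple. The latter means that $A_2(f,\Gamma_f)\,v\ge v$ for some vector $v$ with positive entries.
\item\label{it:smallmaps} Each small map is a homeomorphism, is a $(2,2,2,2)$-map, or is equivalent, as a marked map, to an (anti-)rational map.
\end{enumerate}
\end{theorem}

\section{Multicurves and lower bounds}\label{sec:lower}

The inequality $\CAR(f)\ge Q(f)$ is the main result of \cite{HP2}. We need it for metrics that are not assumed to be Ahlfors regular. The proof combines the curves used in \cite{HP2} with the method of Pansu and Bourdon \cite{Pa,Bou} of putting a measure on a curve family.

\begin{theorem}\label{thm:lower}
Let $f$ be an expanding (anti-)Thurston map without periodic critical points. Suppose that $\lambda_q(f,\Gamma)\ge1$ for a multicurve $\Gamma$ and some $q>1$. Then $S^2$ has positive $q$-dimensional Hausdorff measure in every metric $\varrho'$ that is quasisymmetrically equivalent to a visual metric $\varrho$. In particular, $\Cdim(f)\ge Q(f)$.
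\end{theorem}

\begin{proof}
By \eqref{eq:iterate}, we may assume that $f$ preserves orientation. Let $\lambda=\lambda_q(f,\Gamma)$, and choose $v\ge0$ with $A_qv=\lambda v$ and $\sum_\gamma v_\gamma=1$.

Parametrize each $\gamma\in\Gamma$ by $\R/\Z$. Suppose $\alpha$ is a component of $f^{-1}(\gamma')$ homotopic to $\gamma$, where $\gamma,\gamma'\in\Gamma$. Parametrize it so that $f(\alpha(t))=\gamma'(\pm t\deg\alpha)$ and so that the loops $\gamma$ and $\alpha$ are homotopic. Fix a homotopy $H_\alpha$ from $\gamma$ to $\alpha$.

We define families $\cD_n$ of parametrized components of $f^{-n}(\bigcup\Gamma)$, starting with $\cD_0=\Gamma$. Each $\delta\in\cD_n$ will satisfy $f^n(\delta(t))=\gamma(\pm D_\delta t)$ for some $\gamma\in\Gamma$ and some integer $D_\delta\ge1$. Given such a curve $\delta$ and a curve $\alpha$ homotopic to $\gamma$ as above, lift the homotopy $(t,s)\mapsto H_\alpha(\pm D_\delta t,s)$ by $f^n$, starting at $\delta$. It ends at a component $\delta'$ of $f^{-n}(\alpha)$ with $D_{\delta'}=D_\delta\deg\alpha$, which we call a \emph{child} of $\delta$. The curve $\delta'$ determines $\alpha=f^n(\delta')$, and it determines $\delta$ by lifting the reverse homotopy. So all children are distinct, and we let $\cD_{n+1}$ be the family of all of them. By Corollary~\ref{cor:visual}\ref{it:lifts},
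\begin{equation}\label{eq:child}
\varrho(\delta(t),\delta'(t))\lesssim\Lambda^{-n}\qquad\text{for all }t.
\end{equation}
All these curves are essential, so their $\varrho'$-diameters are bounded below by some $c_0>0$.

Give $\delta\in\cD_n$ the mass
\[
m(\delta):=\lambda^{-n}D_\delta^{1-q}\,v_{f^n(\delta)}.
\]
Since $A_qv=\lambda v$, this is the sum of the masses of its children. Since $\lambda\geq 1$, we also have
\begin{equation}\label{eq:mass}
m(\delta)^{q/(q-1)}\le m(\delta)/D_\delta .
\end{equation}

Let $\{U_i\}$ be a finite cover of $S^2$ by non-empty open sets. Choose $\ell_i\ge0$ with $\Lambda^{-\ell_i}\asymp\diam_\varrho U_i$, and fix $n\ge\max_i\ell_i$. The space $\Omega=\cD_n\times\R/\Z$ carries a probability measure $\mu$, the product of $m$ and Lebesgue measure, and the map $\pi(\delta,t)=\delta(t)$ to $S^2$. A \emph{cell} of level $\ell\le n$ is a set
\[
B=\{\text{descendants of $\delta$ in $\cD_n$}\}\times[k/D_\delta,(k+1)/D_\delta),
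\qquad \delta=\delta_B\in\cD_\ell,\quad 0\le k<D_\delta .
\]
Any two cells are nested or disjoint, and $\mu(B)=m(\delta)/D_\delta$. By \eqref{eq:child} and Corollary~\ref{cor:visual}\ref{it:lifts}, the set $\pi(B)$ lies within distance $\lesssim\Lambda^{-\ell}$ of the point $\delta(k/D_\delta)$. This point is a preimage under $f^\ell$ of one of the points $\gamma(0)$, and it determines $B$ among the cells of level $\ell$.

By Corollary~\ref{cor:visual}\ref{it:count}, only a bounded number of cells $B$ of level $\ell_i$ satisfy $\pi(B)\cap U_i\ne\emptyset$. For each of them, \eqref{eq:qs} gives
\[
a_B:=\diam_{\varrho'}\pi(B)\lesssim\diam_{\varrho'}U_i .
\]
Collect these cells for all $i$, and let $\cK$ consist of the maximal ones. Then $\cK$ is a partition of $\Omega$. For every $\delta\in\cD_n$, the sum of $a_B$ over the cells $B\in\cK$ that meet $\{\delta\}\times\R/\Z$ is at least $c_0$. We multiply by $m(\delta)$, sum over $\delta$, and apply H\"older's inequality and \eqref{eq:mass}:
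\[
c_0\le\sum_{B\in\cK}a_B\,m(\delta_B)
\le\Big(\sum_{B\in\cK}a_B^q\Big)^{1/q}\Big(\sum_{B\in\cK}\mu(B)\Big)^{(q-1)/q}
\lesssim\Big(\sum_i(\diam_{\varrho'}U_i)^q\Big)^{1/q}.
\]
The constants do not depend on the cover. Since $S^2$ is compact, the theorem follows.
\end{proof}

A doubling space has finite Hausdorff dimension, so $Q(f)<\infty$. This recovers the known fact that $f$ has no Levy cycle, since a Levy cycle $\Gamma$ has $\lambda_q(f,\Gamma)\ge1$ for all $q$.

\section{Isotopic maps and upper bounds}\label{sec:upper}

In the following criterion, the map $g$ need not be conjugate to $f$, and the metric $d$ need not be related to a visual metric.

\begin{proposition}\label{prop:criterion}
Let $f$ be an expanding Thurston map without periodic critical points, and let $g$ be isotopic to $f$. Let $\cC\supset P$ be a Jordan curve, $d$ a metric inducing the topology of $S^2$, and $q>1$. If
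\[
s_k:=\sum_{X\text{ a $k$-tile of }g}(\diam_d X)^q\longrightarrow0\qquad\text{as }k\to\infty,
\]
then $\CAR(f)\le q$.
\end{proposition}

\begin{proof}
Let $\varrho$ be a visual metric for $f$; all balls refer to $\varrho$. Write $g=f\circ\phi_1$, and choose an isotopy rel.\ $P$ from $\phi_0=\id$ to $\phi_1$. Lifting it repeatedly \cite[Prop.~11.3]{BM}, we obtain homeomorphisms $\phi_n$ with
\[
f^i\circ\phi_n=\phi_{n-i}\circ g^i\qquad\text{for }0\le i\le n.
\]
In particular, $\phi_n$ takes the $n$-tiles of $g$ to those of $f$. The tracks of the isotopy from $\phi_n$ to $\phi_{n+1}$ are lifts by $f^n$ of the tracks of the original isotopy. So Corollary~\ref{cor:visual}\ref{it:lifts} gives
\begin{equation}\label{eq:shadow}
\sup_{z}\varrho(\phi_n(z),\phi_i(z))\lesssim\Lambda^{-i}\qquad\text{for }n\ge i.
\end{equation}

\begin{claim}
There are $\eta>0$ and $C_1$ with the following property. If $n\geq i$, the set $E$ is connected, and $\diam_d\phi_{n-i}^{-1}(f^i(E))\le\eta$, then $\diam_\varrho E\le C_1\Lambda^{-i}$.
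\end{claim}

Choose $\eta$ so that sets of $d$-diameter at most $\eta$ have $\varrho$-diameter at most $\delta_0$. For $E'=\phi_n^{-1}(E)$ we have
\[
f^i(\phi_i(E'))=g^i(E')=\phi_{n-i}^{-1}(f^i(E)).
\]
Hence $\diam_\varrho\phi_i(E')\lesssim\Lambda^{-i}$ by Theorem~\ref{thm:visual}\ref{it:small}. The claim now follows from \eqref{eq:shadow}.

\smallskip
We verify the hypothesis of Theorem~\ref{thm:carrasco}. Constants may depend on $L$. We can assume that $R\le\diam_\varrho S^2$, since otherwise there are no sequences to consider. Let $i\ge0$ be minimal with $C_1\Lambda^{-i}<R$, and let $n\geq 0$ be minimal with $\Lambda^{-n}\le r$. Then $\Lambda^{-i}\asymp R$ and $\Lambda^{-n}\asymp r$, and $k:=n-i\to\infty$ as $r/R\to0$.

By Theorem~\ref{thm:visual}\ref{it:tiles}, two points $z,z'$ with $\varrho(z,z')\le Lr$ lie in intersecting tiles of level $n-n_0$, where $n_0$ depends only on $L$. So they lie in a connected subset of $B(z,C_2r)$, for a constant $C_2$. For an $n$-tile $X$ of $f$, let $a(X)$ be the $d$-diameter of $\phi_k^{-1}(f^i(X))$, which is a $k$-tile of $g$. Define
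\[
w(z):=\frac1\eta\sum_{X\cap B(z,C_2r)\ne\emptyset}a(X)\qquad\text{for }z\in\cN\cap B(x,2R),
\]
and $w(z):=0$ for all other $z\in\cN$.

Consider a sequence as in Theorem~\ref{thm:carrasco}(ii), stopped at its first point $z_s$ outside $B(x,2R)$. The points $z_0$ and $z_s$ lie in a connected union $E$ of $n$-tiles, each of which meets one of the balls $B(z_l,C_2r)$ with $l<s$. Since $\diam_\varrho E\ge R>C_1\Lambda^{-i}$, the claim shows that the numbers $a(X)$ for these tiles add up to more than $\eta$. Thus $\sum_l w(z_l)\ge1$.

Each ball $B(z,C_2r)$ meets a bounded number of $n$-tiles. By doubling, each $n$-tile meets a bounded number of these balls. So for small $r/R$ we have
\[
\sum_{z\in\cN}w(z)^q\lesssim\sum_{X\subset B(x,3R)}a(X)^q .
\]
By Corollary~\ref{cor:visual}\ref{it:count}, the map $f^i$ has bounded multiplicity on $B(x,3R)$. Therefore each $k$-tile occurs as $f^i(X)$ for a bounded number of tiles $X$ in the last sum. This sum is thus $\lesssim s_k$, which tends to zero as $r/R\to0$.
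\end{proof}

\section{Construction of models}\label{sec:models}

In this section we prove Theorem~\ref{thm:c}. Let $f$ and $q$ be as in its statement, and put $\Gamma=\Gamma_f$. Then $\lambda_q(f,\Gamma)<1\le\lambda_2(f,\Gamma)$, so $q>2$. By Theorem~\ref{thm:canonical} and \eqref{eq:iterate}, these assumptions persist when we replace $f$ by an iterate. We use the notation of Section~\ref{subsec:decomp}.

\subsection{Geometry of the small spheres}

\begin{lemma}\label{lem:normal}
After replacing $f$ by an even iterate, we can choose complex structures on $Y$ and $Y'$, and the maps $j$ within their isotopy classes, so that the following hold.
\begin{enumerate}
\item The map $f\colon Y'\to Y$ is holomorphic and the maps $j$ are conformal.
\item The map $F$ sends each small sphere to a fixed small sphere, and each node to a fixed node.
\item Each fixed node is a critical point of $F$.
\end{enumerate}
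\end{lemma}

\begin{proof}
There are finitely many small spheres and nodes, so (ii) holds for a suitable even iterate. A fixed node of local degree one would come from a curve $\gamma\in\Gamma$ with a homotopic preimage of degree one. This is a Levy curve, which is impossible; so (iii) holds.

Each fixed small sphere contains a node, and hence a fixed node. Its small map therefore has a fixed critical point, and is neither a homeomorphism nor a $(2,2,2,2)$-map. By Theorem~\ref{thm:canonical}\ref{it:smallmaps}, it is equivalent to a marked rational map. This provides a complex structure on the sphere $\widehat S$, and a choice of $j$ that is conformal for the pulled-back structure on $\widehat{S^\sharp}$. On a non-fixed small sphere we use the pullback of the complex structure by $F$. Finally, we give $Y'$ the pullback structure under $f$.
\end{proof}

For $p\in P$, let $\nu(p)$ be twice the least common multiple of the local degrees $\deg(f^n,w)$ over all $n$ and all $w\in f^{-n}(p)$. This is finite, because there are no periodic critical points, and it is at least $4$. Put $\nu=1$ outside $P$. Then $\nu(w)\deg(f,w)$ divides $\nu(f(w))$ for all $w\in S^2$. We regard $\nu$ as a function on $Y$, with $\nu=\infty$ at the nodes. The same divisibility then holds for $F$, with the convention that everything divides $\infty$.

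Each small sphere has at least three points of weight at least $4$. So the orbifold $(Y,\nu)$ has a complete hyperbolic metric $\rho$ of finite area. Near a point $p$ that is not a node, we have $\rho\asymp|z|^{1/\nu(p)-1}|dz|$ in a local coordinate centered at $p$. By the divisibility condition, the branches of $F^{-k}$ lift to holomorphic maps between the orbifold universal covers.

At each node $a$ we choose a \emph{cylindrical coordinate} $\zeta_a$, that is, the negative logarithm of a local coordinate centered at $a$. It takes values in $\C/2\pi i\Z$. Using B\"ottcher coordinates at the fixed nodes and pulling them back to the other nodes, we arrange that
\begin{equation}\label{eq:boettcher}
\zeta_{F(a)}\circ F=\deg(F,a)\,\zeta_a .
\end{equation}
Fix $x_0\ge1$ so large that the \emph{ends} $E_a=\{\re\zeta_a>x_0\}$ are defined, satisfy \eqref{eq:boettcher}, and have disjoint closures that avoid $P$. Their union $E$ is forward invariant. The \emph{core} $K$ is the compact set that remains when the ends and nodes are removed from $Y$. The \emph{depth} is the function $x$ that equals $\re\zeta_a$ on $E_a$ and $x_0$ on $K$.

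Finally, we fix a conformal metric $\sigma$ on $K\cup E$ that equals $|d\zeta_a|$ on each end, equals $\rho$ near $P$, and is smooth and positive elsewhere. Note that $\sigma\asymp\rho$ on $K$.

\subsection{A transfer operator for the small maps}
Let $J(w)$ be the reciprocal of the norm of the derivative of $F$ at $w$, measured in $\sigma$. For a non-negative function $\psi$ on the set of unmarked points of $Y$, and for $t>0$, define
\[
\cL_t\psi(y):=\sum_{F(w)=y}J(w)^t\,\psi(w).
\]

\begin{lemma}\label{lem:transfer}
There are $\kappa<1$ and a Borel function $\psi\asymp x^{-1/2}$ with $\cL_q\psi\le\kappa\psi$.
\end{lemma}

\begin{proof}
Let $J_\rho$ be defined like $J$, but with the metric $\rho$. By the Schwarz lemma, $J_\rho\le1$. Suppose that $w_0\in K$ is mapped to a node $a$ with local degree $D$. In a suitable coordinate at $w_0$ we have $\zeta_a\circ F=-D\log z$, so that $J\asymp|z|^{1/\nu(w_0)}$ and $J_\rho\to0$ as $z\to0$. Away from such points, $J\asymp J_\rho$ on $K$. It follows that
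\begin{equation}\label{eq:exit}
J(w)\lesssim e^{-c\,x(F(w))}\qquad\text{for }w\in K .
\end{equation}

On a fixed small sphere, $F$ has degree at least two, so by comparison of areas it is not a local isometry for $\rho$. Thus the inequality in the Schwarz lemma is strict there, including at the cone points. By compactness, $J_\rho\le\theta$ on the part of $K$ in the fixed spheres, for some $\theta\in[1/2,1)$. On the ends at fixed nodes, $J\le1/2$. An orbit first spends some time, possibly none, in $K$, where $\sigma\asymp\rho$. It then remains in $E$, if it ever gets there. Together with Lemma~\ref{lem:normal}(ii) and \eqref{eq:exit}, this gives
\begin{equation}\label{eq:expansion}
J(w)J(F(w))\cdots J(F^{k-1}(w))\lesssim\theta^k .
\end{equation}

Next we show that
\begin{equation}\label{eq:area}
\one_K\,\cL_2^k\one_K\lesssim1\qquad\text{uniformly in }k.
\end{equation}
Consider the push-forward of the area form of $\rho$ by $F^k$. In an orbifold chart, its density is
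\[
\sum_G\frac{4|G'|^2}{(1-|G|^2)^2},
\]
where $G$ runs over lifts to the unit disk of the branches of $F^{-k}$, one lift for each branch. This function is subharmonic. Its integral is at most the order of the chart times the hyperbolic area of $Y$. By the mean value inequality, it is bounded on compact subsets of the chart, independently of $k$. Since $K$ is compact and $\sigma\asymp\rho$ on $K$, we get \eqref{eq:area}.

Put $\psi_0=x^{-1/2}$. On an end, $F^k$ has the form $\zeta\mapsto D\zeta$ with $D\ge1$. So this end contributes at most $D\cdot D^{-2}(x/D)^{-1/2}\le x^{-1/2}$ to $\cL_2^k\psi_0$ at a point of depth $x$. Hence
\begin{equation}\label{eq:ends}
\cL_2^k(\one_E\psi_0)\lesssim\psi_0\qquad\text{uniformly in }k.
\end{equation}
Sorting the orbits that start in $K$ by their last visit to $K$, we have
\[
\cL_2^k\one_K=\one_K\cL_2^k\one_K+\sum_{l=0}^{k-1}\cL_2^{k-l-1}\Big(\one_E\,\cL_2\big(\one_K\cL_2^l\one_K\big)\Big).
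\]
By \eqref{eq:area}, \eqref{eq:exit}, and \eqref{eq:ends}, each term is $\lesssim\psi_0$. Thus $\cL_2^k\psi_0\lesssim(k+1)\psi_0$, and \eqref{eq:expansion} gives
\[
\cL_q^k\psi_0\lesssim(k+1)\,\theta^{(q-2)k}\psi_0 .
\]
For $\theta^{q-2}<\kappa<1$, the function $\psi=\sum_{k\ge0}\kappa^{-k}\cL_q^k\psi_0$ has the required properties.
\end{proof}

\subsection{Gluing the small spheres}
Let $\omega\in\C^\Gamma$ have entries with large real parts. For each $\gamma\in\Gamma$, truncate the ends at the two nodes $a,b$ of $\gamma$ at depth $\re\omega_\gamma/2$, and glue the boundary circles by the rule
\[
\zeta_a+\zeta_b=\omega_\gamma .
\]
The result is a sphere $Y(\omega)$. It consists of the core $K$ and a flat cylinder $C_\gamma$ for each $\gamma\in\Gamma$. Away from the gluing circles, we identify its points with points of $Y$. In this way it inherits the metric $\sigma$ and the functions $x$ and $\psi$.

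Fix a positive vector $v$ with $A_2v\ge v$, as in Theorem~\ref{thm:canonical}\ref{it:simple}, and put
\[
Y_N:=Y(Nv)
\]
for large real $N$. From now on, all constants are independent of $N$ unless stated otherwise.

Choose a homeomorphism $\varphi_N\colon S^2\to Y_N$ that maps each component $S$ of $S^2\setminus\bigcup\Gamma$ onto its truncation, by an embedding $S\to S$ isotopic to the identity rel.\ $P\cap S$. We do this for one value $N_0$, and obtain the other maps $\varphi_N$ by stretching the cylinders linearly.

Lifting these isotopies by $f$ identifies each piece with the part of $Y'$ that lies in this piece and over the truncation of $Y$. The truncated pieces thus fit together to a sphere $Y_N'$. We get a homeomorphism $\varphi_N'\colon S^2\to Y_N'$ and a branched covering $f_N\colon Y_N'\to Y_N$ such that
\[
f_N\circ\varphi_N'=\varphi_N\circ f,
\]
and $f_N$ agrees with $f\colon Y'\to Y$ on each truncated piece. We give $Y_N'$ the metric $f_N^*\sigma$.

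Let $a'$ be a node of $Y'$ that comes from a curve $\delta$ and lies over the node $a$. Choose a cylindrical coordinate at $a'$ with $\zeta_a\circ f=(\deg\delta)\,\zeta_{a'}$. At the essential nodes of principal pieces we take $\zeta_{a'}=\zeta_{j(a')}\circ j$, which is allowed by \eqref{eq:boettcher}. The gluing in $Y_N'$ at the two nodes $a',b'$ of $\delta$ then has the form
\begin{equation}\label{eq:upglue}
\zeta_{a'}+\zeta_{b'}=\frac{N\,v_{f(\delta)}}{\deg\delta}+i\vartheta_\delta,
\end{equation}
where $\vartheta_\delta\in\R$ is independent of $N$.

\subsection{The model map}
To turn $f_N$ into a self-map, we need an identification of $Y_N'$ with $Y_N$. Put $\varepsilon:=\min_\gamma v_\gamma/(4\deg f)$.

\begin{lemma}\label{lem:h}
For all large $N$ there is a Lipschitz homeomorphism $h\colon Y_N'\to Y_N$, locally bi-Lipschitz outside a finite set, such that $\varphi_N^{-1}\circ h\circ\varphi_N'$ is isotopic to the identity rel.\ $P$. Moreover, there is a constant $x_1>x_0$ such that the following hold for almost every $w\in Y_N'$, with $y=f_N(w)$.
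\begin{enumerate}
\item\label{it:bounded} We have $\|Dh(w)\|\lesssim1$.
\item\label{it:cases} At least one of the following is true:
\begin{enumerate}[label=\normalfont(\alph*)]
\item $w$ lies in a principal piece, $h(w)=j(w)$, and $\|Dh(w)\|=J(j(w))$;
\item $x(h(w))\ge\varepsilon N$;
\item $\|Dh(w)\|\lesssim e^{-cN}$.
\end{enumerate}
\item\label{it:cyl} Suppose that $x(y)\ge x_1$ and $y\in C_{\gamma'}$. Let $\delta$ be the component of $f^{-1}(\gamma')$ that corresponds to the component of $f_N^{-1}(C_{\gamma'})$ containing $w$. If $\delta$ is homotopic to $\gamma\in\Gamma$, then
\[
h(w)\in C_\gamma\quad\text{and}\quad\|Dh(w)\|\le\frac{1+C/N}{\deg\delta}.
\]
If $\delta$ is inessential, then $\|Dh(w)\|\lesssim e^{-c\,x(y)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct an auxiliary sphere $Z_N$ and define $h$ as a composition $Y_N'\to Z_N\to Y_N$.

\smallskip
\emph{Step 1: The sphere $Z_N$.} Each cap $W\subset Y_N'$ is attached to a principal or connecting piece, along the circle where a disk $\Delta$ around an inessential node $a'$ was cut off. Let $Z_N$ be obtained from $Y_N'$ by removing each cap $W$ and putting back $\Delta$.

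On the sphere of a principal piece we use the metric $j^*\sigma$. The sphere of a connecting piece has two essential nodes $a',b'$. We fix an orientation-preserving diffeomorphism from their complement onto $\C/2\pi i\Z$ that equals $-\zeta_{a'}$ near $a'$ and $\zeta_{b'}$ near $b'$, and use it to pull back the flat metric. For large $N$, these metrics fit together on $Z_N$.

Adding the relations \eqref{eq:upglue} over the consecutive curves $\delta$ homotopic to a given $\gamma$, we obtain an isometric identification
\begin{equation}\label{eq:ZN}
Z_N=Y(NA_2v+i\vartheta),
\end{equation}
where $\vartheta\in\R^\Gamma$ is independent of $N$. On the principal pieces this identification is $j$. The connecting pieces lie in the cylinders, at depth at least $2\varepsilon N$.

On the principal and connecting pieces, let $J_0$ be the norm of the identity map from the metric $f^*\sigma$ to the new metric. It does not depend on $N$, and it has the following properties.
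\begin{itemize}
\item On principal pieces, $J_0=J\circ j$.
\item Near an essential node that comes from $\delta$, we have $J_0=1/\deg\delta$.
\item Near an inessential node, $J_0(w)\lesssim e^{-c\,x(f(w))}$, by the computation that gave \eqref{eq:exit}.
\item $J_0$ is bounded. On principal pieces this follows from \eqref{eq:exit} and \eqref{eq:boettcher}. On connecting pieces it holds because the new metric is smooth, while all cone angles of the conformal metric $f^*\sigma$ are at most $2\pi$.
\end{itemize}

\smallskip
\emph{Step 2: Squeezing the caps.} We define $h_1\colon Y_N'\to Z_N$ to be the identity outside the caps. On a cap $W$ it is the composition of three homeomorphisms.

The first one compresses the cylindrical parts of $W$ linearly to the lengths they have for $N=N_0$. It is $1$-Lipschitz. The second one is a fixed bi-Lipschitz map of the resulting disk onto the closed unit disk. We choose it to agree on the boundary with $z/|z|$, where $z=e^{-\zeta_{a'}}$, and to send the point of $P$ in the cap, if there is one, to $0$. Let $\nu$ be the weight of this point, or $\nu=1$ if there is none. We have $\Delta=\{|z|\le r_N\}$ with $r_N\le e^{-cN}$, and the metric on $\Delta$ is $\asymp|z|^{1/\nu-1}|dz|$. The third map is $s\mapsto z=r_N\,s|s|^{\nu-1}$. It is bi-Lipschitz, with Lipschitz constant $\lesssim r_N^{1/\nu}$.

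Thus $h_1$ is a homeomorphism, and $\|Dh_1\|\lesssim e^{-cN}$ on the caps.

\smallskip
\emph{Step 3: Compressing the cylinders.} Using \eqref{eq:ZN}, we define $h_2\colon Z_N\to Y_N$ to be the identity at all points of depth at most $\varepsilon N$. For each $\gamma$, it remains to map a flat cylinder of length $N(A_2v)_\gamma-2\varepsilon N$ onto one of length $Nv_\gamma-2\varepsilon N$. Both have circumference $2\pi$, and the second is not longer than the first, since $A_2v\ge v$. We use an affine map with the prescribed boundary values. Its total shear is determined modulo $2\pi$ by $\vartheta_\gamma$, and we choose a value independent of $N$. Then
\[
\|Dh_2\|\le1+C/N,
\]
and $h_2$ maps points of depth at least $\varepsilon N$ to points of depth at least $\varepsilon N$. We put $h=h_2\circ h_1$.

\smallskip
\emph{Step 4: The isotopy class.} The homeomorphism $\chi=\varphi_N^{-1}\circ h\circ\varphi_N'$ preserves orientation and fixes $P$ pointwise. It maps each essential component of $f^{-1}(\bigcup\Gamma)$ to a homotopic curve, so it fixes the class of each $\gamma\in\Gamma$. By the definition of $j$, it induces the trivial mapping class on each marked small sphere. Hence $\chi$ is isotopic rel.\ $P$ to a product of powers of Dehn twists about the curves of $\Gamma$; see \cite[Sec.~3.6]{FM}.

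All our constructions depend continuously on $N$, so the exponents in this product are independent of $N$. Adding $2\pi$ to the shear in Step~3 changes the corresponding exponent by one. We can therefore choose the shears, independently of $N$, so that $\chi$ is isotopic to the identity.

\smallskip
It remains to check \ref{it:bounded}--\ref{it:cyl}. Outside the caps we have $\|Dh\|\le(1+C/N)J_0$, which together with Step~2 gives \ref{it:bounded}. In \ref{it:cases}, alternative (c) holds on the caps. Outside the caps, (a) holds if $h_1(w)$ has depth less than $\varepsilon N$, and (b) holds otherwise. For large $x_1$, statement \ref{it:cyl} follows outside the caps from the properties of $J_0$. If $w$ lies in a cap, then $\delta$ is inessential, and the estimate follows from Step~2, because $x(y)\lesssim N$.
\end{proof}

Our model is the map
\[
g:=f_N\circ h^{-1}\colon Y_N\to Y_N .
\]
The homeomorphism $\varphi_N$ conjugates it to $f\circ\chi^{-1}$, which is isotopic to $f$.

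\subsection{Decay of the tile sums}
For a non-negative Borel function $\Phi$ on $Y_N$, define almost everywhere
\[
\cM\Phi(y):=\sum_{f_N(w)=y}\|Dh(w)\|^q\,\Phi(h(w)).
\]
Since $f_N$ is a local isometry, $\|Dh(w)\|$ is the norm of the derivative at $y$ of the branch of $g^{-1}$ that sends $y$ to $h(w)$.

\begin{proposition}\label{prop:lyapunov}
For all large $N$, there are $\kappa'<1$ and a function $\Phi$ on $Y_N$, bounded above and below by positive constants, such that $\cM\Phi\le\kappa'\Phi$ almost everywhere.
\end{proposition}

\begin{proof}
Let $\psi$ and $\kappa$ be as in Lemma~\ref{lem:transfer}. Increasing $\kappa<1$ if necessary, we may assume that $\kappa>\lambda_q(f,\Gamma)$. Applying $\sum_{k\ge0}\kappa^{-k}(A_q^{\mathsf T})^k$ to a positive vector, we obtain a positive vector $(u_\gamma)$ with
\begin{equation}\label{eq:u}
\sum_{\gamma\in\Gamma}u_\gamma\,(A_q)_{\gamma,\gamma'}\le\kappa\,u_{\gamma'}\qquad\text{for all }\gamma'\in\Gamma .
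\end{equation}
Let $u$ be the function on $Y_N$ that equals $u_\gamma$ on $C_\gamma$ and vanishes on $K$.

We first estimate $\cM\psi(y)$, using Lemma~\ref{lem:h}\ref{it:bounded} and~\ref{it:cases}. The terms of type (a) are among the terms of $\cL_q\psi(y)$. Each other term is $\lesssim N^{-1/2}$, and there are at most $\deg f$ of them. So
\begin{equation}\label{eq:Mpsi}
\cM\psi\le\kappa\psi+CN^{-1/2}.
\end{equation}

Next we estimate $\cM u(y)$. Suppose that $x(y)\ge x_1$ and $y\in C_{\gamma'}$. A component $\delta$ of $f^{-1}(\gamma')$ accounts for $\deg\delta$ preimages of $y$. By Lemma~\ref{lem:h}\ref{it:cyl}, these contribute at most $(1+C/N)^q(\deg\delta)^{1-q}u_\gamma$ in total if $\delta$ is homotopic to $\gamma$, and at most $Ce^{-c\,x(y)}$ if $\delta$ is inessential. If $x(y)<x_1$, then $\cM u(y)\lesssim1$. With \eqref{eq:u}, we get in all cases
\begin{equation}\label{eq:Mu}
\cM u\le\kappa u+CN^{-1}+Ce^{-cx}.
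\end{equation}

Put $\tau=(1-\kappa)/3$. Since $\psi\asymp x^{-1/2}$, there is $\eta\in(0,1)$, independent of $N$, such that $\eta$ times the last term in \eqref{eq:Mu} is at most $\tau\psi$. Let
\[
\Phi:=\psi+\eta u .
\]
This function is bounded. It also has a positive lower bound independent of $N$, provided by $\psi$ on the core and by $\eta u$ on the cylinders. By \eqref{eq:Mpsi} and \eqref{eq:Mu},
\[
\cM\Phi\le(\kappa+\tau)\Phi+CN^{-1/2}\le(\kappa+2\tau)\Phi
\]
for all large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c}]
Fix $N$ as in Proposition~\ref{prop:lyapunov}; constants may now depend on it. Choose a piecewise smooth Jordan curve in $Y_N$ through the points of $P$ such that both $0$-tiles are bi-Lipschitz equivalent to a closed disk.

Let $X$ be an $n$-tile of $g$, and let $G_X$ be the inverse of the homeomorphism $g^n\colon X\to g^n(X)$. It is Lipschitz on the $0$-tile $g^n(X)$. Since $q>2$, we can apply Morrey's inequality to the distance from $G_X(y)$ to a fixed point of $X$. This gives
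\[
(\diam_\sigma X)^q\lesssim\int_{g^n(X)}\|DG_X\|^q\,dA_\sigma ,
\]
with a constant that depends only on $q$ and the two $0$-tiles. The branches of $g^{-1}$ are locally bi-Lipschitz outside a finite set, so they preserve null sets and the chain rule holds almost everywhere. Summing over $X$, we obtain
\[
\sum_X(\diam_\sigma X)^q\lesssim\int_{Y_N}\cM^n1\,dA_\sigma\lesssim\int_{Y_N}\cM^n\Phi\,dA_\sigma\lesssim(\kappa')^n .
\]
It remains to transport the map, the metric, and the curve to $S^2$ by $\varphi_N$.
\end{proof}

\section{The dimension formula}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:b}]
Suppose that $\Gamma_f=\emptyset$. Then $f^2$ is equivalent to a rational map without periodic critical points. This rational map is expanding, so it is conjugate to $f^2$, and the visual sphere is quasisymmetrically equivalent to the round sphere \cite[Prop.~2.3, Thms.~11.1 and~18.1]{BM}. Since every metric sphere has Hausdorff dimension at least two, part (i) follows.

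Now suppose that $\Gamma_f\ne\emptyset$. By Theorem~\ref{thm:c} and Proposition~\ref{prop:criterion}, we have $\CAR(f)\le q$ for every $q>Q(f,\Gamma_f)$. With Theorem~\ref{thm:lower}, this gives
\begin{equation}\label{eq:chain}
Q(f,\Gamma_f)\le Q(f)\le\Cdim(f)\le\CAR(f)\le Q(f,\Gamma_f).
\end{equation}
At $q=Q(f,\Gamma_f)$, the matrix $A_q(f,\Gamma_f)$ has spectral radius one, so one is an eigenvalue by the Perron--Frobenius theorem. For larger $q$, its spectral radius is less than one. This proves part (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
If $f$ is not a $(2,2,2,2)$-map, then $\Gamma_f\ne\emptyset$, and the statement is contained in \eqref{eq:chain}.

For $(2,2,2,2)$-maps, the value of $\CAR(f)$ is known from \cite{HP3}; here is a short argument. Since $\#P=4$, an obstruction consists of a single curve $\gamma$ and is completely invariant. It suffices to show that $\CAR(f)\le q$ whenever $\lambda_q(f,\{\gamma\})<1$. By \eqref{eq:iterate}, we may assume that $f$ preserves orientation.

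Then $f$ is equivalent to the quotient $g$ of an affine map of $\R^2/\Z^2$ by $z\mapsto-z$; see \cite[Ch.~3]{BM}. Let $L$ be the linear part of this affine map. The curve $\gamma$ corresponds to an eigenvector of $L$, with an integer eigenvalue $a$. If $b$ is the other eigenvalue, then the preimage of $\gamma$ has $|b|$ components, each of degree $|a|$. So $\lambda_q(f,\{\gamma\})=|b||a|^{1-q}$, and $|b|\ge|a|$ because $\gamma$ is an obstruction.

For a polygonal curve through $P$, the map $g$ has $2|ab|^n$ tiles of level $n$. In the flat metric, their diameters are $\lesssim\|L^{-n}\|\lesssim(n+1)|a|^{-n}$. Hence
\[
s_n\lesssim(n+1)^q\,\lambda_q(f,\{\gamma\})^n,
\]
and Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\subsection{Maps of conformal dimension two}

\begin{corollary}\label{cor:two}
Let $f$ be as in Theorem~\ref{thm:b}.
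\begin{enumerate}
\item We have $\Cdim(f)=2$ if and only if $\lambda_2(f,\Gamma)\le1$ for every multicurve $\Gamma$.
\item Suppose that $f$ is obstructed. Then a visual metric is quasisymmetrically equivalent to an Ahlfors $q$-regular metric if and only if $\lambda_q(f,\Gamma_f)<1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $f$ has no Levy cycle, every non-zero irreducible block of a matrix \eqref{eq:matrix} involves a degree greater than one. By Perron--Frobenius theory, $\lambda_q(f,\Gamma)$ is therefore either identically zero or strictly decreasing in $q$. Part (i) now follows from Theorems~\ref{thm:a} and~\ref{thm:b}.

For (ii), recall that if $d$ is Ahlfors $q$-regular and $0<t<1$, then $d^t$ is an equivalent metric that is Ahlfors $(q/t)$-regular. So every $q>Q(f,\Gamma_f)$ occurs, and no smaller one does. By \cite{HP3}, the value $\CAR(f)$ itself can only occur if $f^2$ is conjugate to a rational map or is a $(2,2,2,2)$-map. Both possibilities are excluded by our assumptions.
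\end{proof}

\subsection{Pillows with flaps}
We use a construction from \cite{BHI}. Regard $S^2$ as a pillow, made of two unit squares glued along their boundaries. Divide each face into a grid with $a\ge3$ columns and $b\ge3$ rows. Choose a non-empty set of grid edges that do not touch the seam of the pillow. Slit the sphere along each of them and sew in a \emph{flap}, that is, two quadrilaterals glued along three sides.

The new sphere has a checkerboard tiling. Send the lower left rectangle of the front face to the front face of the pillow by scaling, and extend by reflection to a branched covering. Identifying the new sphere with the pillow by a homeomorphism that is the identity on the seam, we get a Thurston map. Its postcritical set consists of the four corners. These are not critical, so there are no periodic critical points. The endpoints of a slit have local degree at least three, so this is not a $(2,2,2,2)$-map. No $1$-tile meets two opposite sides of the seam, so the map is equivalent to an expanding one \cite[Thm.~14.2]{BM}, which we call $f$.

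Let $n_l$ be the number of flaps attached along vertical edges in row $l$, counting both faces. The horizontal curve $\gamma$ around the pillow has one essential preimage in each row. It is homotopic to $\gamma$ and has degree $a+n_l$.

\begin{corollary}
If $\sum_{l=1}^b(a+n_l)^{-1}\ge1$, then $\Cdim(f)=\CAR(f)$ is the unique solution $Q\geq 2$ of
\[
\sum_{l=1}^b(a+n_l)^{1-Q}=1 .
\]
\end{corollary}

\begin{proof}
The curve $\gamma$ is an obstruction, so $\Gamma_f\ne\emptyset$. By the Gr\"otzsch inequality, the largest modulus of an annulus homotopic to $\gamma$ does not decrease under Thurston's pullback map. Hence no curve crossing $\gamma$ is pinched. Since $\#P=4$, it follows that $\Gamma_f=\{\gamma\}$. Now apply Theorem~\ref{thm:b}.
\end{proof}

For example, take $a=3$, $b=4$, and one flap on a vertical edge. The conformal dimension is then the root $Q\approx2.19$ of $3^{2-Q}+4^{1-Q}=1$. For $a=b=3$ and one flap on a horizontal edge, the conformal dimension is exactly two, although the visual sphere is not quasisymmetrically equivalent to the round sphere.

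\end{document}
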